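\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[a4paper,margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\CayD}{\slashed D}
\newcommand{\db}{\bar\partial}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\Vert #1\Vert}
\renewcommand{\Re}{\operatorname{Re}}

\title{A Cayley fibration of a compact manifold\\ with holonomy $\Spin(7)$}
\author{Claude}
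\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper is concerned with the existence of Cayley fibrations on compact
$\Spin(7)$-manifolds. Following a programme of Kovalev \cite{Kov09}, Englebert
\cite{Eng24} obtained such fibrations on products of a twisted connected sum with
a circle. These products have holonomy $G_2$, and the case of full holonomy was
left open. Braun and Sch\"afer-Nameki \cite{BS18} conjectured that there are
$\Spin(7)$-manifolds fibred by Cayley K3 surfaces, Donaldson \cite{Don16}
described the adiabatic limit of Cayley fibrations, and Trinca \cite{Tri21}
studied non-compact examples. Recently Lin, Majewski and Rzemieniecki
\cite{LMR26} proved that on a compact manifold of full holonomy any Cayley
fibration has singular fibres. To our knowledge no such fibration was known to
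exist. We construct one.

\begin{thm}\label{thm_main}
There is a compact torsion-free $\Spin(7)$-manifold $M$ with holonomy exactly
$\Spin(7)$ and a Cayley fibration $\pi:M\to B$ with the following properties.
\begin{itemize}
\item[(i)] The base $B$ is a smooth $4$-manifold homeomorphic to
$\#^4\overline{\CP}{}^2$, and $\pi$ is Lipschitz.
\item[(ii)] Over the complement of twenty disjoint embedded $2$-tori in $B$, the
map $\pi$ is a smooth fibre bundle with fibre the K3 manifold.
\item[(iii)] Every fibre over these tori is conically singular with four singular
points. Each of its cones is linearly isomorphic to
$\{x_1^2+x_2^2+x_3^2=0\}\subset\C^3$.
\end{itemize}
The manifold $M$ is simply connected and has $(b^2,b^3,b^4)=(4,38,210)$.
\end{thm}

The fibres are pairwise disjoint and cover $M$, so this is a strong fibration in
the terminology of \cite{Eng24}. We glue $M$ from two asymptotically cylindrical
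halves. One is a Calabi--Yau fourfold. The other is the quotient of a Calabi--Yau
threefold times a torus by a free antiholomorphic involution. Both are fibred by
complex surfaces, and on the neck their complex structures differ by a
hyperk\"ahler rotation.

The fibration must then survive the perturbation to a torsion-free structure. The
stability theorem of \cite{Eng24} does not apply here, for two reasons. It
requires unobstructed singular fibres, while a K3 fibre with four nodes has
negative virtual dimension. It also places conditions on the critical rates of
the cones, and these depend on the value at the node of a Ricci-flat metric that
we do not know. We overcome both problems by making the entire construction
invariant under the group $\Z_2^4$, in such a way that each node has stabiliser
$\Z_2^2$. We call the resulting local model a symmetric nodal tube
(Definition \ref{dfn_tube}).

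\begin{thm}\label{thm_stability}
Let $f:Y\to\Delta\times E$ be a symmetric nodal tube with group $G$, and let
$\Phi_0$ be the Cayley form of any $G$-invariant Calabi--Yau structure on $Y$.
There is a smaller disc $\Delta'\ni0$ such that for every $G$-invariant
$\Spin(7)$-structure $\Phi$ sufficiently $C^6$-close to $\Phi_0$, there is a
bi-Lipschitz embedding $f^{-1}(\Delta'\times E)\to Y$ taking the smooth fibres to
smooth $\Phi$-Cayleys and the nodal fibres to conically singular $\Phi$-Cayleys.
\end{thm}

Apart from the symmetry, nothing is assumed about the number of nodes in a fibre
or about the metric at the nodes. This rests on an eigenvalue bound that holds
for all conics at once (Lemma \ref{lem_conic}). We make no claim about
perturbations that break the symmetry.

Several ideas come from earlier work. Proving disjointness by bounding the
deformation vector fields of rates $-1$ and $0$ is the strategy of \cite{Eng24},
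although we do not use the stability or gluing theorems of that paper. Quadric
cones with general coefficients appear in Lotay's work on coassociative
singularities \cite{Lot09}. Our gluing is a variant of the twisted connected sum
\cite{Kov03,CHNP15}, from which we also take the form of the matching argument,
and of the generalised connected sum proposed in \cite{BS18}; see also
\cite{DY15}. Our threefolds are building blocks with involution in the sense of
Nordstr\"om \cite{Nor18}, but we place the pointwise fixed fibre in the interior
instead of at infinity. The perturbation to a torsion-free structure is Joyce's
\cite{Joy00}.

\subsubsection*{Notation}
The expressions $A\lesssim B$ and $A=O(B)$ stand for $|A|\le CB$, with $C$
independent of the fibre, the perturbation and the neck length. A H\"older
exponent $\alpha\in(0,1)$ is fixed throughout. Cohomology is real unless stated
otherwise. We put $q(x)=x_1^2+x_2^2+x_3^2$ on $\C^3$, and $K\cong\Z_2^2$ is the
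group that changes the signs of an even number of $x_1,x_2,x_3$.

\section{Preliminaries}

\subsection{$\Spin(7)$ and Cayley geometry}

We refer to \cite{HL82,McL98} and \cite[Ch.~10]{Joy00} for the following facts. A
$\Spin(7)$-structure $\Phi$ is torsion-free if $d\Phi=0$. A compact simply
connected torsion-free $\Spin(7)$-manifold has holonomy $\Spin(7)$, $\SU(4)$,
$\mathrm{Sp}(2)$ or $\SU(2)\times\SU(2)$ \cite[Thm.~10.6.1]{Joy00}. In the last
three cases it is K\"ahler.

There is a $\Lambda^2$-valued $4$-form $\tau_\Phi$, depending pointwise on
$\Phi$, such that
\begin{equation}\label{eq_HL}
\Phi(P)^2+|\tau_\Phi(P)|^2=1
\end{equation}
for all oriented $4$-planes $P$. The \textbf{Cayley planes}, on which
$\Phi(P)=1$, form a submanifold of codimension four in the Grassmannian, and the
derivative of $\tau_\Phi$ has rank four along it.

Let $F$ be Cayley for a reference structure $\Phi_0$, and let $\mathcal E\to F$
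be the image of this derivative. Fix an auxiliary metric $\hat g$. The
\textbf{graph} of a $\hat g$-normal field $v$ is the map
$p\mapsto\exp^{\hat g}_p v(p)$. We define a section $\cF_\Phi(v)$ of $\mathcal E$
by evaluating $\tau_\Phi$ on the tangent plane of the graph, transporting the
result back to $p$ with $\hat g$, and projecting to $\mathcal E_p$. If $|v|$,
$|\nabla v|$ and $|\Phi-\Phi_0|$ are small, then $\cF_\Phi(v)=0$ exactly when the
graph is $\Phi$-Cayley. Indeed, near $T_pF$ the projection of $\tau_\Phi$ is a
submersion on the Grassmannian, and its zero set contains the Cayley planes and
has the same dimension. Here $\nabla$ is the ambient connection, and the required
smallness does not depend on the curvature of $F$.

The linearisation of $\cF_{\Phi_0}$ at $0$ is the \textbf{Cayley operator}
$\CayD$. It is elliptic, and on the quotient normal bundle it is independent of
$\hat g$. For compact $F$ its index is
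$\frac12(\chi(F)+\operatorname{sign}(F))-[F]\cdot[F]$.

\subsection{Calabi--Yau geometry}

A Calabi--Yau fourfold $(Y,\omega,\Omega)$, normalised by
$\omega^4/4!=\Omega\wedge\bar\Omega/16$, has the torsion-free Cayley form
$\Phi_0=\frac12\omega^2+\Re\Omega$. Its complex surfaces are Cayley. Let $F$ be a
fibre of a holomorphic submersion $(t,w)$, and define a holomorphic $2$-form on
$F$ by $\Omega=dt\wedge dw\wedge\Omega_F$. We describe a normal field $v$ by the
two functions
\[
v^t=dt(v),\qquad v^w=dw(v).
\]
The next lemma is a form of the known description of $\CayD$ on complex surfaces
\cite{Moo19}.

\begin{lem}\label{lem_complex}
If $v^t$ and $v^w$ are holomorphic then $\CayD v=0$. Conversely, let $\CayD v=0$.
\begin{itemize}
\item[(i)] The form $d(v^t\,dv^w\wedge\Omega_F)$ is a fixed positive multiple of
$|\db v|^2\vol_F$.
\item[(ii)] Suppose $Y$ is open in a flat orthogonal product $\C^3\times\C$, with
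$t$ a function on $\C^3$ and $w$ the coordinate on $\C$. Then $v^w$ is harmonic,
and if it is constant then $v^t$ is holomorphic.
\end{itemize}
\end{lem}

\begin{proof}
Choose $\SU(4)$-coordinates $z_1,\dots,z_4$ on $T_pY$ with $T_pF=\{z_3=z_4=0\}$.
Consider the graph of a real linear map $(v^3,v^4)$ over $T_pF$, and put
$C_{ij}=\partial v^i/\partial\bar z_j$. To second order, on this graph
$\vol-\frac12\omega^2=2\sum|C_{ij}|^2\vol_F$ and $\Omega=4\det(C)\vol_F$. Hence
\[
\vol-\Phi_0=2\big(|C_{31}-\bar C_{42}|^2+|C_{32}+\bar C_{41}|^2\big)\vol_F
\]
to second order. The form $\Phi_0$ is parallel, and the normal connection has
$(0,1)$-part $\db$. So by \eqref{eq_HL} the equation $\CayD v=0$ reads
\[
C_{31}=\bar C_{42},\qquad C_{32}=-\bar C_{41},\qquad\text{where }C=\db v.
\]
This gives the first claim. For a solution we have
$dv^t\wedge dv^w\wedge\Omega_F=4\det(C)\vol_F=2\sum|C_{ij}|^2\vol_F$, which is
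(i). In case (ii) we take $z_4$ to be a multiple of $w$. The equations then say
that $*\overline{\db v^w}$ is a non-zero constant multiple of
$\db v^t\wedge\Omega_F=d(v^t\Omega_F)$. Applying $d$ gives $\db^*\db v^w=0$, and
both assertions follow.
\end{proof}

If $F$ is a compact K3 fibre, (i) shows that $\ker\CayD$ consists of the constant
pairs $(v^t,v^w)\in\C^2$. The index is $\frac12(24-16)=4$, so $\CayD$ is
surjective.

\subsection{Manifolds with cylindrical ends}

We will use the existence and uniqueness theorems of Haskins, Hein and
Nordstr\"om.

\begin{thm}[{\cite[Thms.~D and E, and the remark after Thm.~D]{HHN15}}]
\label{thm_HHN}
Let $\overline W$ be a compact K\"ahler orbifold of dimension at least two, and
$\overline D$ an anticanonical orbifold divisor with smooth complement $W$.
Assume that the orbifold normal bundle of $\overline D$ is $(\C\times D)/\Z_m$,
where $D$ is a compact connected complex manifold, and a generator acts by
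$e^{2\pi i/m}$ on $\C$ and by an automorphism of order $m$ on $D$. Let $\Omega$
be a meromorphic volume form with a simple pole along $\overline D$, and
$\mathfrak k$ a K\"ahler class on $\overline W$.

Then there is $\omega\in\mathfrak k|_W$ such that $(\omega,\Omega)$ is a
Calabi--Yau structure. In a tubular neighbourhood of $\overline D$ it converges
exponentially, with all derivatives, to a product structure on
$(\R\times S^1\times D)/\Z_m$, where $D$ carries the Ricci-flat metric in the
class induced by $\mathfrak k$. Two cohomologous asymptotically cylindrical
K\"ahler forms on $W$ with the same volume form and exponentially decaying
difference are equal.
\end{thm}

Two smooth tubular neighbourhood maps inducing the identity on the normal bundle
differ by exponentially small terms in cylindrical coordinates. We may therefore
use any such map.

\subsection{Fibrations}

A compact Cayley is \textbf{conically singular} if it is smoothly embedded away
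from finitely many points, and in coordinates centred at each of these it is
parametrised by $x\mapsto x+u(x)$. Here $x$ runs over a neighbourhood of the
vertex in a cone with smooth link, and $|\nabla^ku|=O(|x|^{\mu-k})$ for some
$\mu>1$ and all $k$.

\begin{dfn}
A \textbf{Cayley fibration} of a compact $\Spin(7)$-manifold is a continuous map
onto a closed $4$-manifold whose fibres are smooth or conically singular Cayley
submanifolds.
\end{dfn}

\begin{dfn}\label{dfn_tube}
Let $t:U\to\Delta$ be a proper holomorphic map from a smooth threefold to a disc
about $0\in\C$, with smooth K3 fibres over $\Delta\setminus0$. Let a finite group
$G$ act holomorphically on $U$, preserving $t$. Assume that the critical points
form one $G$-orbit, and that one of them has coordinates $x\in\C^3$ in which
$t=q(x)$ and the stabiliser acts as $K$. Let $E$ be an elliptic curve with flat
coordinate $w$ and trivial $G$-action. We call
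$f=(t,w):Y=U\times E\to\Delta\times E$ a \textbf{symmetric nodal tube}.
\end{dfn}

The Calabi--Yau metrics that we consider on $Y$ need not be products.

\section{Stability of fibrations}

\subsection{Smooth fibres}

Let $f:Y\to B$ be a proper holomorphic submersion from a Calabi--Yau fourfold,
with K3 fibres $F_b$. For a $\hat g$-normal field $v$ along $F_b$, let
$\langle v\rangle\in T_bB$ be the $\hat g$-average of $df(v)$ over $F_b$.

\begin{lem}\label{lem_smooth}
For $b$ in a compact set there are $s_0,\eps_0>0$ with the following property. If
$\eps=\nm{\Phi-\Phi_0}_{C^5}<\eps_0$ and $e\in T_bB$ has $|e|<\eps_0$, then there
is a unique normal field $v(b,e)$ with $C^{1,\alpha}$-norm less than $s_0$,
average $e$ and $\Phi$-Cayley graph. Its norm is $O(\eps+|e|)$. If $e$ is a
smooth vector field on the base, the $v(b,e(b))$ form a smooth vector field of
$C^1$-norm $O(\eps+\nm e_{C^1})$. The constants depend only on bounds for the
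geometry near the fibres and for the inverse of
$v\mapsto(\CayD v,\langle v\rangle)$.
\end{lem}

\begin{proof}
The last map is an isomorphism by the remark after Lemma \ref{lem_complex}. We
apply the implicit function theorem to $(\cF_\Phi(v),\langle v\rangle)=(0,e)$,
with $b$ as a parameter. Since $\cF_{\Phi_0}(0)=0$ for all $b$, the partial
derivative of the left hand side in $b$ is $O(\eps+\nm v_{C^{1,\alpha}})$. This
gives the $C^1$-bound. Smoothness follows from elliptic regularity.
\end{proof}

\subsection{Quadric cones}

In this subsection $\C^3\times\C$ has its standard metric and
$t=\sum c_ix_i^2$, with arbitrary $c_i\ne0$. Let $C=\{t=0\}\setminus0\subset\C^3$.
Its link $L$ is a circle bundle over a conic $\Gamma\subset\CP^2$, where $\CP^2$
has holomorphic sectional curvature $4$.

\begin{lem}\label{lem_conic}
Every non-constant $K$-invariant eigenfunction of the Laplacian of $\Gamma$ has
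eigenvalue at least $8$.
\end{lem}

\begin{proof}
The conic has area $2\pi$ and Gauss curvature at most $4$. The quotient
$O=\Gamma/K$ is a sphere of area $\pi/2$ with three cone points of angle $\pi$,
the images of $\{x_i=0\}$. Put $I(A)=2\sqrt{A(\pi/2-A)}$.

Bol's inequality \cite{Bol41} states that a smooth disc of curvature at most $4$,
area $A$ and boundary length $l$ satisfies $l^2\ge4\pi A-4A^2$. A simple closed
curve in $O$ that avoids the cone points bounds a disc containing at most one of
them. We apply Bol's inequality to this disc, or to its smooth double cover
branched at the cone point. In both cases $l^2\ge2\pi A-4A^2$, that is
$l\ge I(A)$. As $I(A)=I(\pi/2-A)$, this also holds for the complementary disc.

Now let a region of area $A$ be bounded by finitely many disjoint curves of this
kind. Each of them bounds a disc of area $A_j\le\pi/4$. Modulo $2$ and up to a
constant, the indicator function of the region is the sum of those of the discs.
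So the discs cover the region or its complement, and
$\sum A_j\ge\min(A,\pi/2-A)$. The function $I$ is concave and increasing on
$[0,\pi/4]$ with $I(0)=0$. The boundary therefore has length at least
$\sum I(A_j)\ge I(A)$.

On the round sphere of curvature $4$, a cap of area $2A$ has boundary length
$2I(A)$. Given a real eigenfunction $\phi$ on $O$ of mean zero, let $\phi^*$ be
the function on this sphere whose superlevel sets are concentric caps of twice
the area of those of $\phi$. Then $\phi^*$ has mean zero and
$\int(\phi^*)^2=2\int\phi^2$. The regular level sets of $\phi$ avoid the cone
points, so the coarea formula gives $\int|d\phi^*|^2\le2\int|d\phi|^2$, as in
\cite{BBG85}. The first non-zero eigenvalue of the round sphere is $8$.
\end{proof}

\begin{prop}\label{prop_gap}
The first non-zero $K$-invariant eigenvalue $\lambda_1^K(L)$ of the Laplacian of
$L$ is greater than $3$.
\end{prop}

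\begin{proof}
Otherwise there is an invariant harmonic function $\phi\ne0$ on $C$ which is
homogeneous of degree $\lambda\in(0,1]$, with eigenvalue $\lambda(\lambda+2)$ on
$L$. After decomposing and conjugating, we may assume that
$\phi(e^{i\theta}x)=e^{im\theta}\phi(x)$ for an integer $m\ge0$. Stokes' theorem
gives
\[
\int_{|x|\le1}\big(|\partial\phi|^2+|\db\phi|^2\big)=\lambda\int_L|\phi|^2,
\qquad
\int_{|x|\le1}\big(|\partial\phi|^2-|\db\phi|^2\big)=m\int_L|\phi|^2.
\]
Hence $m\le\lambda$, with equality only for holomorphic $\phi$. If $m=1$, then
$\phi$ is a holomorphic section of $\mathcal O_\Gamma(1)$ and thus a linear form.
No non-zero linear form is $K$-invariant. If $m=0$, then $\phi|_L$ descends to an
invariant eigenfunction on $\Gamma$ with eigenvalue in $(0,3]$, contradicting
Lemma \ref{lem_conic}.
\end{proof}

\begin{prop}\label{prop_liouville}
Let $1<\mu<2$ satisfy $\mu(\mu+2)<\lambda_1^K(L)$, and let
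$\delta\in\{\mu,\mu-2\}$. Let $v$ be a $K$-invariant solution of $\CayD v=0$ on
the smooth part of a fibre of $(t,w)$, with $|v|\lesssim|x|^\delta$.
\begin{itemize}
\item[(i)] If $t=0$ on this fibre, then $v=0$.
\item[(ii)] If $t\ne0$ and $\delta=\mu$, then $v^w$ is constant and $v^t$ is a
linear combination of the $x_i^2$.
\item[(iii)] If $t\ne0$ and $\delta=\mu-2$, then $v^w=0$ and $v^t$ is constant.
\end{itemize}
\end{prop}

\begin{proof}
We have $|v^w|\lesssim|x|^\delta$ and $|v^t|\lesssim|x|^{\delta+1}$, and $v^w$ is
harmonic by Lemma \ref{lem_complex}. The only degree in $(-2,\mu]$ of an
invariant homogeneous harmonic function on $C$ is $0$.

In case (i), separation of variables gives $v^w=0$. So $v^t$ is holomorphic.
Since $\delta+1\notin\Z$, its Laurent series along each complex line in the cone
vanishes.

If $t\ne0$, the fibre has one end, asymptotic to $C$. The asymptotic theory on
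conical ends \cite{LM85} allows us to lower the growth rate of an invariant
harmonic function until it meets one of the above degrees. So $v^w$ is a constant
plus a decaying function, and it is constant by the maximum principle. Hence
$v^t$ is holomorphic, with a pole of order at most $\delta+1$ along the conic at
infinity. It is therefore a polynomial of degree at most two in case (ii), and
constant in case (iii). The invariant polynomials of degree at most two are
spanned by $1$ and the $x_i^2$, and $1$ is a combination of the $x_i^2$ on the
fibre.
\end{proof}

\subsection{Uniform linear estimates}\label{sec_linear}

For the rest of this section $Y$ is a symmetric nodal tube with an invariant
Calabi--Yau structure. All objects are $G$-invariant, so we describe them near
one node only. We take $\hat g$ to be a product metric on $U\times E$ which is
Euclidean in the coordinates $(x,w)$ near the node. There a normal field has the
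form
\begin{equation}\label{eq_normal}
v=\Big(\frac{v^t\,\bar x}{2|x|^2},\,v^w\Big)\in\C^3\times\C.
\end{equation}
Let $\chi(|x|)$ be a cut-off function supported in this region and equal to $1$
near $x=0$. Let $\rho$ be a function on $U$ which equals $|x|$ near the node and
is smooth and positive away from the nodes. For a section $s$ over a fibre $F_b$
we put
\[
\nm s_{k,\delta}=\sup_{p\in F_b}\rho(p)^{-\delta}\nm s_{C^{k,\alpha}(B_p)},
\]
and denote the corresponding space by $C^{k,\alpha}_\delta$. Here $B_p$ is the
ball of radius $\rho(p)/10$ in $F_b$, with distances measured in units of
$\rho(p)$. The values of $s$ are not rescaled. The rescaled balls have uniformly
bounded geometry, so
\begin{equation}\label{eq_schauder}
\nm u_{1,\delta}\lesssim\nm{\CayD u}_{0,\delta-1}+\sup\rho^{-\delta}|u|.
\end{equation}

The coordinates $x_1,x_2,x_3,w$ transform by distinct characters of $K$, so the
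Calabi--Yau metric at $(0,w)$ is diagonal. After scaling the coordinates it is
one of the models of the previous subsection. The eigenvalue $\lambda_1^K(L)$
depends continuously on $w\in E$. By Proposition \ref{prop_gap} we can therefore
fix $\mu\in(1,2)$ such that Proposition \ref{prop_liouville} applies for all $w$.

For small $t\ne0$ we mark four points on the fibre over $b=(t,w)$. For $i=1,2,3$
let $P_i$ be a point on the $x_i$-axis with $x_i^2=t$. The two choices are
exchanged by $K$. Let $Q=(Q(t),w)$, where $Q(t)$ is a smooth local section of
$U\to\Delta$ that avoids the support of $\chi$. Finally put
\[
\mathcal K=\Big\{\kappa=(a,c)\in\C^3\times\C:\sum a_i=0\Big\},\qquad
\ell_\kappa^t=2\sum a_ix_i^2,\quad\ell_\kappa^w=c.
\]
The normal field $\ell_\kappa$ is holomorphic. So $\CayD(\chi\ell_\kappa)$ is
supported where $d\chi\ne0$, and is $O(|\kappa|)$ in every weighted norm.

\begin{prop}\label{prop_linear}
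There is $t_0>0$ such that the following hold uniformly for $0<|t|\le t_0$ and
$w\in E$.
\begin{itemize}
\item[(a)] Let $\mathcal X_b$ be the space of pairs
$(\kappa,u)\in\mathcal K\times C^{1,\alpha}_\mu$ with
\[
u^t(P_1)=u^t(P_2)=u^t(P_3)=u^w(P_1)=u^w(Q)=0.
\]
Then $(\kappa,u)\mapsto\CayD(\chi\ell_\kappa+u)$ is an isomorphism
$\mathcal X_b\to C^{0,\alpha}_{\mu-1}$ with uniformly bounded inverse.
\item[(b)] If $\sum_iu^t(P_i)=0$, then
$\nm u_{1,\mu-2}\lesssim\nm{\CayD u}_{0,\mu-3}+|u^w(Q)|$.
\end{itemize}
\end{prop}

\begin{proof}
On invariant sections $\CayD$ is still surjective with kernel $\C^2$. The map in
(a) thus has real index $4+6-10=0$, and it suffices to prove the estimate. We
treat both cases together, with $\delta=\mu$ in (a), and with $\delta=\mu-2$ and
$\kappa=0$ in (b). If the claim fails, there are $t_n\to0$, $w_n\to w$ and
$(\kappa_n,u_n)$ satisfying the conditions at the $P_i$, such that
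\[
|\kappa_n|+\nm{u_n}_{1,\delta}=1,\qquad
\nm{\CayD(\chi\ell_{\kappa_n}+u_n)}_{0,\delta-1}+|u_n^w(Q)|\longrightarrow0.
\]
We pass to subsequences freely.

Away from the nodes we obtain a limit $v=\chi\ell_\kappa+u$ on the nodal fibre,
with $\CayD v=0$, $v^w(Q)=0$ and $\nm u_{1,\delta}<\infty$. In both cases
$v\in C^{1,\alpha}_{\mu-2}$. Since $|\Omega_F|\lesssim\rho^{-1}$, the integral of
$v^t\,dv^w\wedge\Omega_F$ over $\{\rho=r\}$ is
\[
O(r^{\mu-1}\cdot r^{\mu-3}\cdot r^{-1}\cdot r^3)=O(r^{2\mu-2}),
\]
which tends to zero with $r$. By Lemma \ref{lem_complex}(i), $v^t$ and $v^w$ are
holomorphic. The nodal fibre is compact, connected and normal, so they are
constant. Now $v^t$ tends to zero at the nodes and $v^w(Q)=0$, so $v=0$. In case
(a) it follows that $|\ell_\kappa|=O(\rho^\mu)$ on the cone. Then $c=0$, and
$\sum a_ix_i^2$ is a multiple of $q$, which forces $a=0$. Hence $\kappa_n\to0$,
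$u_n\to0$ uniformly away from the nodes, and $\nm{\CayD u_n}_{0,\delta-1}\to0$.

By \eqref{eq_schauder} there are points $p_n$ at which $\rho^{-\delta}|u_n|$ is
bounded below, and we must have $r_n=\rho(p_n)\to0$. The fields
$r_n^{-\delta}u_n(r_nx)$ are defined on larger and larger parts of
$\{q=t_n/r_n^2\}$, where $|t_n|/r_n^2\le1$. They converge to a non-zero
$K$-invariant solution of the flat equation on $\{q=t_\infty\}\setminus0$, which
is $O(|x|^\delta)$. If $t_\infty=0$, this contradicts
Proposition \ref{prop_liouville}(i). If $t_\infty\ne0$, the conditions at the
$P_i$ pass to the limit. They force the solutions in
Proposition \ref{prop_liouville}(ii) and (iii) to vanish, which is again a
contradiction.
\end{proof}

\subsection{Nodal and nearly nodal fibres}

We call an invariant $\Spin(7)$-structure on $Y$ \textbf{adapted} if, at each
point $(0,w)$, all complex $2$-planes in $\C^3\times0$ are Cayley.

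\begin{lem}\label{lem_adapt}
If $\Phi$ is invariant and $C^6$-close to $\Phi_0$, there is an equivariant
diffeomorphism $\psi$, equal to the identity outside the support of $\chi$, such
that $\psi^*\Phi$ is adapted and
$\nm{\psi^*\Phi-\Phi_0}_{C^5}\lesssim\nm{\Phi-\Phi_0}_{C^6}$.
\end{lem}

\begin{proof}
There is a unique linear map $A(w)$ near the identity such that
$A^*\Phi(0,w)=\Phi_0(0,w)$ and $\log A$ is orthogonal to the Lie algebra of the
stabiliser of $\Phi_0(0,w)$. It is smooth in $w$, and it commutes with $K$ by
uniqueness. Hence it splits into real linear maps $A'\oplus A''$ on
$\C^3\oplus\C$. Put $\psi(x,w)=(x+\chi\cdot(A'(w)-1)x,\,w)$. At $(0,w)$ we have
$\psi^*\Phi=(1\oplus(A'')^{-1})^*\Phi_0$, and the map $1\oplus(A'')^{-1}$ fixes
$\C^3\times0$ pointwise.
\end{proof}

Next we integrate $\ell_\kappa$ to exact solutions of the flat problem. For small
$a$ and $x\ne0$, let $\xi_a(x)\in\C$ be the small solution of
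\[
\sum_i(1+a_i)^{-2}\big(x_i+\xi_a(x)\bar x_i\big)^2=q(x).
\]
It is smooth in $(a,x)$, $K$-invariant, and homogeneous of degree zero in $x$.
Put $m_\kappa=(\xi_a(x)\bar x,\,c)$. This normal field has the following
properties.
\begin{itemize}
\item Its graph over $F_{(t,w)}$ lies in the complex surface
$\{\sum(1+a_i)^{-2}x_i^2=t\}\times\{w+c\}$.
\item We have $m_0=0$, and the derivative of $m_\kappa$ at $\kappa=0$ is
$\kappa\mapsto\ell_\kappa$.
\item We have $|m_\kappa|+|\nabla m_\kappa|\lesssim|\kappa|$, where $\nabla$ is
the derivative in all directions of $Y$.
\end{itemize}
On the $x_i$-axis we have $\xi_a\bar x_i=a_ix_i$. This gives the exact identity
\begin{equation}\label{eq_trace}
\sum_im_\kappa^t(P_i)=2t\sum_ia_i=0.
\end{equation}
We will solve the equation
\[
\cG_b(\kappa,u):=\cF_\Phi(\chi m_\kappa+u)=0.
\]
To differentiate in $b$ we identify nearby fibres by $\hat g$-horizontal
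transport. We write $\partial_t\cG$ and $\partial_w\cG$ for the derivative in a
real unit direction of the $t$- or $w$-plane, with $\kappa$ and the functions
$u^t,u^w$ held fixed.

\begin{lem}\label{lem_nonlinear}
Let $\Phi$ be adapted, and suppose that $\eps=\nm{\Phi-\Phi_0}_{C^5}$ and
$s=|\kappa|+\nm u_{1,\mu}$ are small. Put $\theta=(\eps+s)^{2-\mu}$. Then,
uniformly in $b$:
\begin{itemize}
\item[(i)] $\nm{\cG_b(0,0)}_{0,\mu-1}\lesssim\eps^{2-\mu}$;
\item[(ii)] the derivative of $\cG_b$ at $(\kappa,u)$ differs from the operator
of Proposition \ref{prop_linear}(a) by $O(\theta)$ in operator norm;
\item[(iii)] the linearisation $\mathcal L$ of $\cF_\Phi$ at $\chi m_\kappa+u$
differs from $\CayD$ by $O(\theta)$ as an operator
$C^{1,\alpha}_{\mu-2}\to C^{0,\alpha}_{\mu-3}$;
\item[(iv)] $\nm{\partial_w\cG}_{0,\mu-1}+\nm{\partial_t\cG}_{0,\mu-3}
\lesssim\theta$.
\end{itemize}
\end{lem}

\begin{proof}
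Near a point where $\chi=1$ and $\rho=r$, write $x=rx'$ and $u=ru'$, and keep $w$
as an unscaled parameter. Then $\nm{u'}_{C^{1,\alpha}}\lesssim sr^{\mu-1}$. The
tangent plane of the graph is a smooth function of $(x',a,du')$ which is
independent of $r$. The form $\Phi$ is evaluated at the point
\begin{equation}\label{eq_point}
(0,w+c)+r\big((x'+\xi_a(x')\bar x',0)+u'\big),
\end{equation}
and the projection to $\mathcal E$ uses $\Phi_0$ at $(rx',w)$. So on all fibres
at once
\[
\cG=\Psi(x',w,\kappa,u',du'),
\]
where $\Psi$ is bounded in $C^4$ independently of $r$, and changes by $O(\eps)$
in $C^4$ when $\Phi$ is replaced by $\Phi_0$. Write
\[
\Psi=\Psi_0(x',w,\kappa)+\Psi_1\cdot(u',du'),
\]
with $\Psi_1$ bounded in $C^3$.

Suppose we put $r=0$ in \eqref{eq_point}. Then $\Psi_0$ vanishes identically,
because the graph of $m_\kappa$ is tangent to complex planes in $\C^3\times0$ and
$\Phi$ is adapted. Hence $\Psi_0=O(r)$ in $C^4$. On the other hand $\Psi_0$
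vanishes for $(\Phi,\kappa)=(\Phi_0,0)$. It follows that $\Psi_0$, and the
difference between $\partial_\kappa\Psi_0$ and its value at $(\Phi_0,0)$, are
bounded in $C^2(x',w)$ by a multiple of
\[
\min(r,\eps+s)\le\theta r^{\mu-1}.
\]
The term $\Psi_1\cdot(u',du')$ and its partial derivatives in $x'$, $w$ and
$\kappa$ are $O(sr^{\mu-1})$ in $C^{0,\alpha}$. The derivative of $\Psi$ in
$(u',du')$ differs from the rescaled coefficients of $\CayD$ by $O(\eps+s)$ in
$C^{0,\alpha}$. This proves (i), (ii), (iii) and the bound on $\partial_w\cG$.

By \eqref{eq_normal}, the horizontal lift of a unit vector in the $t$-plane is
$r^{-2}$ times a fixed smooth vector field in the variable $x'$. With $u^t$ and
$u^w$ held fixed, the variation of $(u',du')$ along the latter field is linear in
$(u',du')$, with smooth bounded coefficients. So
$\partial_t\cG=O(r^{-2}\theta r^{\mu-1})$ in $C^{0,\alpha}$, which completes
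(iv). Where $\rho$ is bounded below, the same estimates hold without rescaling.
\end{proof}

\begin{prop}\label{prop_tube}
Let $\Phi$ be adapted, with $\eps=\nm{\Phi-\Phi_0}_{C^5}$ sufficiently small.
Then there is a Lipschitz vector field $v$ on $\{|t|<t_0\}\subset Y$ with the
following properties.
\begin{itemize}
\item[(i)] For $t\ne0$ it is smooth and normal to the fibres, and its graph over
each fibre is $\Phi$-Cayley.
\item[(ii)] As $\eps\to0$, its Lipschitz norm tends to zero, and so does its
$C^{1,\alpha}$-norm on the fibres with $|t|\ge t_0/2$, uniformly.
\item[(iii)] Its graph over each nodal fibre is a conically singular
$\Phi$-Cayley, with cones linearly isomorphic to $\{q=0\}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $t\ne0$. By Proposition \ref{prop_linear}(a) and
Lemma \ref{lem_nonlinear}(i),(ii), the contraction principle applies on a ball of
fixed radius in $\mathcal X_b$. It gives a unique zero $(\kappa,u)$ of $\cG_b$ in
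this ball, with $s\lesssim\eps^{2-\mu}$. Thus $\theta\to0$ as $\eps\to0$,
uniformly in $b$. Put $v=\chi m_\kappa+u$. By the implicit function theorem and
elliptic regularity, $v$ is smooth on $\{t\ne0\}$. The field $v$ and its
derivative along the fibres are $O(s)$. It remains to bound the derivatives
across the fibres. We use a dot for the derivatives of $\kappa$ and of the
components of $u$.

\emph{The $w$-direction.} Horizontal transport preserves the four marked points,
so $(\dot\kappa,\dot u)\in\mathcal X_b$. Differentiating the equation gives
$d\cG_b(\dot\kappa,\dot u)=-\partial_w\cG$. By Proposition \ref{prop_linear}(a)
and Lemma \ref{lem_nonlinear}(ii),(iv) we get
$|\dot\kappa|+\nm{\dot u}_{1,\mu}\lesssim\theta$. So the derivative of $v$ in
this direction is $O(\theta)$.

\emph{The $t$-direction.} Here we estimate only the combination
\[
y=\chi\,\partial_\kappa m_\kappa(\dot\kappa)+\dot u,
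\qquad\text{which solves}\qquad\mathcal Ly=-\partial_t\cG.
\]
By \eqref{eq_normal} horizontal transport preserves the coordinate axes, so
$\dot u^t(P_i)=0$. Together with \eqref{eq_trace} this gives $\sum y^t(P_i)=0$.
Differentiating $u^w(Q)=0$ gives $|y^w(Q)|\lesssim s$.
Proposition \ref{prop_linear}(b) and Lemma \ref{lem_nonlinear}(iii),(iv) now
yield
\[
\nm y_{1,\mu-2}\lesssim\theta\nm y_{1,\mu-2}+\theta,
\]
and hence $|y|\lesssim\theta\rho^{\mu-2}$. Let $X$ be the horizontal lift of our
unit direction, so that $|X|$ is comparable to $\rho^{-1}$. Then $\nabla_Xv$ is
the sum of $y$, the derivative of $\chi m_\kappa$ at fixed $\kappa$, and a term
$O(\rho^{-2}|u|)$ from differentiating the frame in \eqref{eq_normal}. Therefore
\[
|\nabla_Xv|/|X|\lesssim\theta\rho^{\mu-1}+|\kappa|+s\rho^{\mu-1}\lesssim\theta.
\]

We have shown that $|v|+|\nabla v|$ is uniformly small on the complement of the
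complex hypersurface $\{t=0\}$. Almost every segment in a coordinate chart avoids
this hypersurface. So $v$ extends across it with small Lipschitz norm, which
proves (i) and (ii).

For (iii), fix $w$ and let $t\to0$. A subsequence of the $(\kappa,u)$ converges,
in $C^1$ away from the nodes. So on the nodal fibre $v=\chi m_\kappa+u$ solves
$\cF_\Phi(v)=0$, with $\nm u_{1,\mu}$ small. In the rescaled charts of
Lemma \ref{lem_nonlinear} this is a uniformly elliptic equation for $u'$. Since
$\Phi$ is smooth, its inhomogeneous term $\Psi_0$ is $O(r)$ in every $C^k$.
Elliptic regularity gives $|\nabla^ku|=O(\rho^{\mu-k})$ for all $k$. Finally,
$x\mapsto x+\xi_a(x)\bar x$ is a homogeneous diffeomorphism from
$\{q=0\}\setminus0$ onto the punctured cone $\{\sum(1+a_i)^{-2}x_i^2=0\}$. The
graph is thus conically singular at $(0,w+c)$ with this cone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_stability}]
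Apply Proposition \ref{prop_tube} to the structure $\psi^*\Phi$ of
Lemma \ref{lem_adapt}. In charts of a fixed size, $\exp(v)$ differs from the
identity by a map of small Lipschitz norm. As it is also uniformly close to the
identity, it is a bi-Lipschitz embedding. The required map is $\psi\circ\exp(v)$.
\end{proof}

\section{Gluing construction of a fibration with full holonomy}

\subsection{Matching diagonal K3 surfaces}

Let $a_1,\dots,a_6\in\C^3$ be vectors of which any three are independent. The
three quadrics
\[
a_1x_1^2+\dots+a_6x_6^2=0
\]
cut out a smooth K3 surface of degree $8$ in $\CP^5$, which we call a
\textbf{diagonal octic}. By the residue formula, a change of signs of the
coordinates multiplies the holomorphic $2$-form by the product of the signs. The
even sign changes, taken modulo $\pm1$, thus form a symplectic group
$G\cong\Z_2^4$.

\begin{prop}\label{prop_matching}
There is a hyperk\"ahler K3 surface $(S,\omega_1,\omega_2,\omega_3)$ with an
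action of $G$ preserving each $\omega_i$, such that the following holds. Let
$S_+$ and $S_-$ be the complex surfaces with holomorphic forms
$\omega_2+i\omega_3$ and $\omega_3+i\omega_1$. Both are diagonal octics on which
$G$ acts as the group of even sign changes. Their hyperplane classes are
$H_+=[\omega_1]$ and $H_-=[\omega_2]$. Moreover, $S_-$ has real coefficients, and
the involution $\iota:x_6\mapsto-x_6$ of $S_+$ is complex conjugation on $S_-$.
\end{prop}

\begin{proof}
\emph{The lattice.} Let $A$ be the Jacobian of a very general curve of genus two,
with principal polarisation $\Theta$. By a classical theorem of Klein, its Kummer
surface is a diagonal octic. In this model the sixteen exceptional curves $E_i$
are lines, and the translations by $2$-torsion points are the even sign changes
(see \cite[Ch.~6]{GH78} and \cite{Sko10,Dol19}). Let $\Lambda$ be the second
integral cohomology of this surface, and $n=\frac12\sum E_i$. Then
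\[
\Lambda^G\otimes\Q=H^2(A,\Q)\oplus\Q n,
\]
where $n^2=-8$ and the intersection form of $A$ is doubled. The hyperplane class
$H$ is invariant and algebraic, so it is a combination of $\Theta$ and $n$. From
$H\cdot E_i=1$ and $H^2=8$ we get $H=2\Theta-n$.

In a suitable basis of $H^1(A,\Z)$ we have $\Theta=e_{12}+e_{34}$. The form
$\Theta'=e_{12}+e_{13}-e_{24}$ also has Pfaffian $1$, so an element of
$\mathrm{SL}(4,\Z)$ takes $\Theta$ to $\Theta'$. After an isotopy making it
complex linear near the $2$-torsion points, it lifts to a diffeomorphism of the
Kummer surface. The induced isometry $\varphi$ of $\Lambda$ permutes the $E_i$
and normalises $G$. Put $H'=\varphi(H)=2\Theta'-n$. Since
$\int_A\Theta\wedge\Theta'=1$, we find
\[
H\cdot H'=8-8=0.
\]

\emph{The periods.} The complement $\Lambda_0$ of $H$ in $\Lambda^G$ has
signature $(2,4)$. Let $\mathcal D$ be its period domain, of complex dimension
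four. Call a point of $\mathcal D$ good if it is the period of a diagonal octic,
for a marking that takes the hyperplane class to $H$ and the even sign changes to
$G$. The isometries of $\Lambda$ which fix $H$ and commute with $G$ preserve the
good points. They act on $\mathcal D$ through an arithmetic group, since every
isometry of $\Lambda_0$ that is trivial on the discriminant group extends by the
identity on $\Lambda_0^\perp$.

The sextuples $(a_j)$ form a connected variety. Its period map to the arithmetic
quotient is algebraic by Borel's theorem \cite{Bor72}. By the Torelli theorem,
the period determines the surface together with $H$ and the $G$-action. These
determine the $x_j$ up to scale, and hence the six points $[a_j]\in\CP^2$ up to
projective equivalence. So the image has dimension four, and contains a Zariski
open subset of a component. Conjugating an octic and negating its marking shows
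that the good points are preserved by complex conjugation, which exchanges the
two components of $\mathcal D$. Thus all points outside a nowhere dense closed
analytic subset of $\mathcal D$ are good.

\emph{The matching.} Consider the $k\in\Lambda^G\otimes\R$ with $k^2=8$ and
$k\cdot H=k\cdot H'=0$. They are the real points of a smooth affine quadric of
dimension four. The maps
\[
k\longmapsto[H'+ik],\qquad k\longmapsto[\varphi^{-1}(k+iH)]
\]
are real analytic, totally real immersions into $\mathcal D$. By dimension, both
images are good for generic $k$. Fix such a $k$, and let $S_+$ be the marked
octic with period $H'+ik$. Let $\omega_1\in H$ be its Ricci-flat K\"ahler form,
and $\omega_2+i\omega_3$ the holomorphic form in the class $H'+ik$. These forms
are $G$-invariant. The rotated surface $S_-$ has period $k+iH$ and K\"ahler class
$H'$. The Torelli theorem identifies it with the octic given by the second good
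point, with $H'$ as hyperplane class. Automorphisms of a K3 surface act
faithfully on cohomology and $\varphi$ normalises $G$, so $G$ again acts by the
even sign changes.

\emph{The real structure.} The involution $\iota$ fixes $\omega_1$ and negates
$\omega_2$ and $\omega_3$. On $S_-$ it is therefore antiholomorphic and negates
the hyperplane class, so it is induced by an antilinear map of $\C^6$. It
commutes with $G$, whose fixed points in $\CP^5$ are the six coordinate points.
Only the trivial permutation of the coordinates acts trivially on $G$, so
$\iota(x)_j=c_j\bar x_j$. Since $\iota^2=1$, the $|c_j|$ are equal. After
rescaling the coordinates $\iota$ becomes complex conjugation. The net of
quadrics is then real.
\end{proof}

\subsection{Building blocks}\label{sec_blocks}

Let $S$ be a diagonal octic. Choose $a_0\in\C^3$ generically, so that any three
of $a_0,\dots,a_6$ are independent and the ten non-zero numbers
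\[
s_{ij}=-\frac{\det(a_0,a_i,a_j)}{\det(a_6,a_i,a_j)},\qquad1\le i<j\le5,
\]
are distinct. The threefold $\{\sum_{j=0}^6a_jx_j^2=0\}\subset\CP^6$ is smooth,
and its anticanonical class is the hyperplane class $H$. Let $Z$ be its blow-up
along the smooth curve $\{x_0=x_6=0\}$. Then $z=x_6/x_0$ defines a map
$Z\to\CP^1$ with anticanonical fibres, and the fibre over $\infty$ is $S$. The
class $H+[S]$ is ample and restricts to $H$ on $S$. The complement of $S$ is
\[
V=\Big\{(a_0+z^2a_6)x_0^2+\sum_{j=1}^5a_jx_j^2=0\Big\}\subset\CP^5\times\C.
\]
We let $G$ act on $Z$ by the even sign changes of $x_1,\dots,x_5$. This preserves
$z$ and extends the action on $S$.

\begin{lem}\label{lem_block}
The map $z:V\to\C$ has twenty singular fibres, over the points $\pm\sqrt{s_{ij}}$,
with four nodes each. The product of a neighbourhood of any one of them with an
elliptic curve is a symmetric nodal tube. The manifold $V$ is simply connected,
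with $H^2(V)=\R H$ and $b^3(V)=59$.
\end{lem}

\begin{proof}
A point of a fibre is singular exactly when the coefficient vectors of its
non-zero coordinates lie in a plane. The vector $a_0+z^2a_6$ is never a multiple
of one of $a_1,\dots,a_5$, because the $s_{ij}$ are distinct. So at a singular
point $z^2=s_{ij}$ for some $i,j$, and the non-zero coordinates are precisely
$x_0,x_i,x_j$. Put $x_0=1$. Then $x_i^2$ and $x_j^2$ are determined, which gives
four points forming one $G$-orbit. The remaining three $x_k$ are local
coordinates on $V$, and the stabiliser acts on them as $K$. Applying
$\det(\cdot,a_i,a_j)$ to the equations gives
\[
\det(a_6,a_i,a_j)(z^2-s_{ij})=-\sum_k\det(a_k,a_i,a_j)x_k^2.
\]
After scaling the $x_k$ this reads $t=q(x)$, with $t=z^2-s_{ij}$.

Up to homotopy, $V$ is a K3 surface with one $3$-cell attached for each of the
$80$ nodes. So it is simply connected. The Lefschetz theorem gives
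$H^2(Z)=\R H\oplus\R[S]$, and hence $H^2(V)=\R H$. It follows that
$b^3(V)=80-21$.
\end{proof}

We apply this to $S_\pm$ and obtain $V_\pm\subset Z_\pm$. On $Z_+$, the map
$x_6\mapsto-x_6$ is a holomorphic involution $\beta$ covering $z\mapsto-z$. For
$Z_-$ we choose $a_0$ real. By adding a large multiple of $a_6$ to $a_0$ we make
all $s_{ij}$ negative, so that no critical value is real. Complex conjugation is
then an antiholomorphic involution $\sigma$ of $Z_-$ covering $z\mapsto\bar z$.
Both $\beta$ and $\sigma$ commute with $G$ and restrict to $\iota$ on $S$.

\subsection{The two halves}

We begin with the neck. Let $y_0\in\R$ and $y_1,y_2,y_3\in\R/2\pi\Z$, and put
\[
\eta_1=dy_{01}+dy_{23},\qquad\eta_2=dy_{02}+dy_{31},\qquad\eta_3=dy_{03}+dy_{12}.
\]
On $\R\times T^3\times S$ we consider two Calabi--Yau structures:
\begin{align*}
\omega_+^\infty&=\eta_1+\omega_1,&
\Omega_+^\infty&=(\eta_2+i\eta_3)\wedge(\omega_2+i\omega_3),\\
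\omega_-^\infty&=\eta_2+\omega_2,&
\Omega_-^\infty&=-(\eta_3+i\eta_1)\wedge(\omega_3+i\omega_1).
\end{align*}
Let $E=\C/2\pi(\Z+i\Z)$. These are the product structures on
$\C^*\times E\times S_\pm$ in the coordinates
\[
z_+=e^{y_0+iy_1},\quad w_+=y_2+iy_3,\qquad
z_-=e^{-y_0-iy_2},\quad w_-=y_3+iy_1.
\]
They have the same Cayley form
\[
\Phi_\infty=dy_{0123}+\vol_S+\eta_1\wedge\omega_1+\eta_2\wedge\omega_2
-\eta_3\wedge\omega_3.
\]
This form is invariant under $G$ and under the free involution
\[
\gamma(y_0,y_1,y_2,y_3,p)=(y_0,\,y_1+\pi,\,-y_2,\,-y_3,\,\iota(p)).
\]
It descends to $\R\times N$, where $N=(T^3\times S)/\gamma$. The involution
preserves $(\omega_+^\infty,\Omega_+^\infty)$, and it takes
$(\omega_-^\infty,\Omega_-^\infty)$ to $(-\omega_-^\infty,\bar\Omega_-^\infty)$.
In the complex coordinates it acts by
\[
(z_+,w_+)\mapsto(-z_+,-w_+),\qquad(z_-,w_-)\mapsto(\bar z_-,-\bar w_-+i\pi).
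\]

We trivialise $Z_\pm$ over a disc about $\infty$ by radial parallel transport for
an invariant connection. This identifies the end of $V_\pm\times E$ with the
region $\pm y_0\gg0$ in $\R\times T^3\times S$, compatibly with $G$ and with the
fibrations. Under this identification $\gamma$ extends to the involutions
\[
\gamma_+=(\beta,\ w\mapsto-w)\ \text{ of }V_+\times E,\qquad
\gamma_-=(\sigma,\ w\mapsto-\bar w+i\pi)\ \text{ of }V_-\times E.
\]

The involution $\gamma_-$ is free, even on the base $\C\times E$. We put
\[
M_-=(V_-\times E)/\gamma_-\longrightarrow B_-=(\C\times E)/\gamma_-.
\]
The involution $\gamma_+$ fixes four smooth fibres pointwise. Let $B_+$ be the
minimal resolution of the four nodes of $(\C\times E)/\pm1$. The equations of
$V_+$ involve $z$ only through $z^2$. So $(V_+\times E)/\gamma_+$ is the pullback
of the family $V_+/\beta\to\C$ by the map $z^2:(\C\times E)/\pm1\to\C$, and this
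family is smooth over $0$. We define
\[
M_+\longrightarrow B_+
\]
to be its pullback to $B_+$. This is the crepant resolution of
$(V_+\times E)/\gamma_+$ obtained by blowing up four K3 surfaces of transverse
$A_1$-singularities. The fibres over the exceptional curves of $B_+$ are smooth.

On each side the involution permutes the twenty critical values freely. So each
of the maps $M_\pm\to B_\pm$ is singular over ten disjoint tori. Near each torus
it is a symmetric nodal tube by Lemma \ref{lem_block}.

\begin{prop}\label{prop_halves}
There are $G$-invariant torsion-free $\Spin(7)$-structures $\Phi_\pm$ on $M_\pm$,
and $\lambda>0$, such that $\Phi_\pm-\Phi_\infty=O(e^{-\lambda|y_0|})$ with all
derivatives. They come from $G$-invariant Calabi--Yau structures on $M_+$ and on
$V_-\times E$.
\end{prop}

\begin{proof}
On $Z_\pm\times E$ there is a unique meromorphic volume form $\Omega_\pm$ with a
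simple pole along $S\times E$ that is asymptotic to $\Omega_\pm^\infty$. Since it
is determined by its residue, it is $G$-invariant, and it satisfies
$\gamma_+^*\Omega_+=\Omega_+$ and $\gamma_-^*\Omega_-=\bar\Omega_-$. Let
$\mathfrak k_\pm$ be the sum of $H_\pm+[S]$ and the class of the flat area form
of $E$.

On the negative side we apply Theorem \ref{thm_HHN} to $Z_-\times E$ with
$D=S_-\times E$, $m=1$ and the class $\mathfrak k_-$. On the positive side we
apply it to the blow-up of $(Z_+\times E)/\gamma_+$ along the four fixed fibres
over $z=0$. Here $D=S_+\times E$ and $m=2$, since $\gamma_+$ acts by $-1$ on the
normal coordinate $1/z$ and by $(\iota,-1)$ on $D$. The complement of the divisor
is the smooth manifold $M_+$. As K\"ahler class we use $\mathfrak k_+$ minus a
small multiple of the exceptional divisors.

We obtain K\"ahler forms $\omega_\pm$. Their limits on $D$ are fixed by the
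K\"ahler class, and the length of the circle is fixed by $\Omega_\pm$. So they
are asymptotic to $\omega_\pm^\infty$. For $g\in G$, the form $g^*\omega_\pm$ has
the same class, volume form and limit as $\omega_\pm$, and so the two are equal.
In the same way $-\gamma_-^*\omega_-=\omega_-$. Hence
$\frac12\omega_-^2+\Re\Omega_-$ descends to $M_-$.
\end{proof}

\subsection{Gluing and perturbation}

For large $T$ we cut off $M_+$ at $y_0=T+2$ and $M_-$ at $y_0=-T-2$. We identify
$(T-2,T+2)\times N\subset M_+$ with $(-T-2,-T+2)\times N\subset M_-$ by
translation, and glue the bases in the same way. This gives closed manifolds and
a smooth $G$-invariant map
\[
f:M\longrightarrow B,
\]
whose diffeomorphism type does not depend on $T$. It is a K3 bundle away from
twenty disjoint tori.

\begin{prop}\label{prop_torsionfree}
For large $T$ there is a $G$-invariant torsion-free $\Spin(7)$-structure
$\tilde\Phi_T$ on $M$ with $\nm{\tilde\Phi_T-\Phi_\pm}_{C^6}=O(e^{-\lambda T})$
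on the respective halves.
\end{prop}

\begin{proof}
We follow Joyce \cite[\S\S13.6--13.7]{Joy00}, keeping track of the symmetry and
of higher derivatives. Integrating along the ends gives
$\Phi_\pm-\Phi_\infty=d\zeta_\pm$, with $\zeta_\pm$ invariant and
$O(e^{-\lambda|y_0|})$. Interpolating between $\zeta_+$ and $\zeta_-$ in the
middle of the overlap, we obtain a closed invariant $4$-form $\Xi$ on $M$. Let
$\mathrm{pr}$ be the natural smooth retraction from a neighbourhood of the bundle
of Cayley forms onto that bundle \cite[\S10.5]{Joy00}. Put
$\Phi_T=\mathrm{pr}(\Xi)$ and $\phi=\Xi-\Phi_T$. The metrics of the $\Phi_T$ have
uniformly bounded geometry. We use the norm
$\nm\cdot=\nm\cdot_{C^{6,\alpha}}+\nm\cdot_{L^2}$. As $\phi$ is supported in the
overlap, $\nm\phi=O(e^{-\lambda T})$.

Anti-self-dual $4$-forms $\eta$ are tangent to the bundle of Cayley forms. So for
small $\eta$ we have $\mathrm{pr}(\Phi_T+\eta)=\Phi_T+\eta-R(\eta)$, where
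\[
\nm{R(\eta)-R(\eta')}\lesssim(\nm\eta+\nm{\eta'})\nm{\eta-\eta'}.
\]
For a $4$-form $\xi$ with coexact part $\xi_c$, put $\Pi\xi=\xi_c-*\xi_c$. This
form is anti-self-dual, and it satisfies $d\Pi\xi=d\xi$ and
$\nm{\Pi\xi}_{L^2}\le\sqrt2\nm\xi_{L^2}$. Anti-self-duality gives
$d^*\Pi\xi=\pm*d\xi$. The interior Schauder estimate for $d+d^*$ on balls of a
fixed size thus shows that $\nm{\Pi\xi}\lesssim\nm\xi$, uniformly in $T$.

By the contraction principle, $\eta=\Pi(\phi+R(\eta))$ has an invariant solution
with $\nm\eta=O(e^{-\lambda T})$. Then $\tilde\Phi_T=\mathrm{pr}(\Phi_T+\eta)$
satisfies $d\tilde\Phi_T=d\Phi_T+d\phi=0$. The operator $d$ has injective symbol
on anti-self-dual forms, so elliptic regularity for $d\eta-dR(\eta)=d\phi$ shows
that $\eta$ is smooth.
\end{proof}

\begin{prop}\label{prop_fibration}
For large $T$ there is a bi-Lipschitz homeomorphism $h$ of $M$ such that
$\pi=f\circ h^{-1}$ is a Cayley fibration of $(M,\tilde\Phi_T)$ satisfying (ii)
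and (iii) of Theorem \ref{thm_main}.
\end{prop}

\begin{proof}
Fix invariant auxiliary metrics on $M_\pm$ which are as in
Section \ref{sec_linear} on the tubes, and equal to the metric of $\Phi_\infty$
far out on the ends. They glue to a metric $\hat g$ on $M$. By
Lemma \ref{lem_adapt} there is a diffeomorphism $\psi$, supported in the tubes,
such that $\Phi=\psi^*\tilde\Phi_T$ is adapted on each tube. As $T\to\infty$ we
have $\nm{\Phi-\Phi_\pm}_{C^5}\to0$ on the respective halves.

The twenty tubes and their reference structures do not depend on $T$. So
Proposition \ref{prop_tube} gives a vector field $v$ over $\{|t|<t_0\}$ in each
tube, whose Lipschitz norm tends to zero.

Outside the sets $\{|t|<t_0/2\}$ we use Lemma \ref{lem_smooth}, with reference
structure $\Phi_+$ or $\Phi_-$. Its constants are uniform in the fibre and in
$T$. Indeed, along the ends of $M_\pm$ all data converge smoothly to those of the
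product $\R^4\times S$, for which $(\CayD,\langle\cdot\rangle)$ is invertible as
well. The fields $v(b,e)$ are characterised in terms of $\Phi$, $f$ and $\hat g$
alone, so the two reference structures give the same fields on the overlap.

Over $t_0/2<|t|<t_0$ put $e(b)=\langle v|_{F_b}\rangle$. Then $\nm e_{C^1}\to0$,
and $v|_{F_b}=v(b,e(b))$ by uniqueness. Let $\chi_1(|t|)$ be a cut-off function
equal to $1$ near $t_0/2$ and to $0$ near $t_0$. We replace $v$ by
$v(b,\chi_1e(b))$ in this region, and extend it by $v(b,0)$ over the rest of $B$.
The result is a Lipschitz vector field on $M$ whose Lipschitz norm tends to zero.
It is smooth away from the singular fibres, and its graph over every fibre is
$\Phi$-Cayley.

The metrics $\hat g$ have uniformly bounded geometry. So for large $T$ the map
$\exp(v)$ is a local bi-Lipschitz homeomorphism, and hence a covering of the
compact manifold $M$. It is homotopic to the identity, so it is a homeomorphism.
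Away from the singular fibres it is a diffeomorphism. We put
$h=\psi\circ\exp(v)$. The singular fibres are described by Lemma \ref{lem_block}
and Proposition \ref{prop_tube}(iii).
\end{proof}

\subsection{Topology and holonomy}

\begin{prop}\label{prop_topology}
The manifolds $M$ and $B$ are simply connected, and $B$ is homeomorphic to
$\#^4\overline{\CP}{}^2$. The map $f^*:H^2(B)\to H^2(M)$ is an isomorphism, and
$M$ has $(b^2,b^3,b^4)=(4,38,210)$.
\end{prop}

\begin{proof}
The space $(V_+\times E)/\gamma_+$ is the quotient of the simply connected
manifold $V_+\times\C$ by $\Z^2\rtimes\Z_2$. This group is generated by elements
with fixed points, so the quotient is simply connected, and so is its resolution
$M_+$. The preimage of $N$ in the universal cover $V_-\times\C$ of $M_-$ is
connected, so $\pi_1(N)\to\pi_1(M_-)$ is onto. By van Kampen's theorem
$\pi_1(M)=1$. The same argument applies to $B$.

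We compute the cohomology of the quotients by taking invariants. We have
$H^1(M_+)=0$ and $H^1(M_-)=H^1(N)=\R[dy_1]$. The involution $\gamma_-$ negates
both $H_-$ and the area form of $E$, so $H^2(M_-)=0$. A basis of $H^2(M_+)$ is
given by $H_+$, $[dy_{23}]$ and the four exceptional divisors. The quotient
$S_+/\iota$ is a smooth intersection of two quadrics in $\CP^4$, so
$H^2(S)^\iota$ has dimension $6$ and
\[
H^2(N)=H^2(S)^\iota\oplus\R[dy_{23}]
\]
has dimension $7$. The map $H^2(M_+)\to H^2(N)$ has rank two, and its kernel is
spanned by the exceptional divisors. By the Mayer--Vietoris sequence these form a
basis of $H^2(M)$. In the same way the four exceptional curves form a basis of
$H^2(B)$, and the divisors are their pullbacks. The curves are disjoint and have
square $-2$. So the intersection form of $B$ is negative definite and unimodular
of rank four, and hence diagonal. Freedman's theorem \cite{Fre82} identifies $B$.

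For $b^3$ we use the residue sequence
\[
0\longrightarrow H^3(Z_\pm)\longrightarrow H^3(V_\pm)\longrightarrow H_\pm^\perp
\longrightarrow0,
\]
where $H_\pm^\perp\subset H^2(S)$ has dimension $21$. The restriction of a class
to $S^1\times S$ is the product of the angular class with its residue. The
sequence gives $b^3(Z_\pm)=38$. The family $V_+/\beta\to\C$ has $40$ nodes, so
$\dim H^3(V_+)^\beta=40-21=19$ as in Lemma \ref{lem_block}. Hence
$\dim H^3(Z_+)^\beta=19-5=14$. The involution $\sigma$ exchanges $H^{p,q}$ and
$H^{q,p}$, so $\dim H^3(Z_-)^\sigma=19$. Now
\[
H^3(M_+)=H^3(V_+)^\beta,\qquad
H^3(M_-)=H^3(V_-)^\sigma\oplus\R\,(H_-\cup[dy_3]).
\]
These three summands restrict on $N$ to classes in $[dy_1]\cup H^2(S)$,
$[dy_2]\cup H^2(S)$ and $[dy_3]\cup H^2(S)$ respectively, and the last one
injects. So the kernel of $H^3(M_+)\oplus H^3(M_-)\to H^3(N)$ has dimension
$14+19$. Adding the $5$-dimensional cokernel in degree two gives $b^3(M)=38$.

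Finally, $M_-$ and $N$ have Euler characteristic zero. The quotient
$(V_+\times E)/\gamma_+$ has Euler characteristic $\frac12(0+4\cdot24)=48$, and
the resolution adds $4\cdot24$. So $\chi(M)=144$, and $b^4(M)=210$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Take $(M,\tilde\Phi_T)$ for large $T$. By Propositions \ref{prop_fibration} and
\ref{prop_topology}, only the holonomy remains to be determined. Every class in
$H^2(M)$ is pulled back from a $4$-manifold, so its fourth power vanishes. Hence
$M$ admits no K\"ahler metric. As $M$ is compact and simply connected, the
holonomy of $\tilde\Phi_T$ is $\Spin(7)$.
\end{proof}

\begin{rem}
A K3 fibre and the base $\#^4\overline{\CP}{}^2$ form one of the two
configurations to which \cite{LMR26} reduces a hypothetical non-singular
fibration with full holonomy, before excluding both by gauge theory.
Theorem \ref{thm_main} shows that this fibre and base do occur once conical
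singularities are allowed over a union of tori.
\end{rem}

\end{document}
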